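\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vph}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\cL}{\mathcal L}

\title{\bf\large SIMPLE SINGULARITIES OF THE HARMONIC MAP FLOW\\ INTO $S^2$ ARE NOT GENERIC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that only a meagre set of smooth initial maps leads the harmonic map flow into $S^2$ to a finite-time singularity with a single bubble of degree $\pm1$. No symmetry or blow-up rate is assumed. In particular, a generic degree one map of energy below $12\pi$ flows smoothly for all time.
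\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented Riemannian surface. The energy of a map $u:\Sigma\to S^2\subset\R^3$ is
$$E(u)=\frac12\int|\nabla u|^2,$$
and its $L^2$-gradient flow \cite{ES} is $u_t=\Delta u+|\nabla u|^2u$. A smooth initial map $u_0$ generates a smooth solution on a maximal interval $[0,T)$. If $T<\infty$, then $u(t)$ has a weak limit $u(T)$, and the lost energy
$$\lim_{t\uparrow T}E(u(t))-E(u(T))$$
is carried by bubbles and is a positive multiple of $4\pi$ \cite{Struwe,Qing}. We call the singularity \emph{simple} if the loss is exactly $4\pi$. When $u_0$ has degree one and $E(u_0)<12\pi$, this is the only possibility, because a loss of $8\pi$ would leave a map of odd degree.

Finite-time singularities were first found by Chang, Ding and Ye \cite{CDY}, for rotationally symmetric maps. They occur for degree one maps from $S^2$ to itself with energy arbitrarily close to $4\pi$ \cite[Theorem 5.5]{T96}. For this reason Topping's flow proof of the degree one rigidity estimate \cite{T20} starts by balancing the map. Rapha\"el and Schweyer \cite{RS1} constructed blow-up that is stable under symmetric perturbations. D\'avila, del Pino and Wei \cite{DPW} constructed blow-up without symmetry, and showed that it persists on a set of data of codimension one.

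On the basis of formal asymptotics and numerics, van den Berg and Williams \cite{BW} predicted that such singularities are nevertheless unstable: after a generic perturbation the bubble should rotate rapidly and expand again. A related mechanism for Schr\"odinger maps appears in \cite{MRR}. We prove instability for every simple singularity.

\begin{thm}\label{main}
The set of initial maps whose flow ends in a simple singularity at a finite time is meagre in $C^\infty(\Sigma,S^2)$.
\end{thm}

\begin{cor}\label{cor}
{\rm(a)} Among smooth degree one maps $u_0:\Sigma\to S^2$ with $E(u_0)<12\pi$, those whose flow is smooth for all $t\geq0$ form a dense $G_\delta$ set.

{\rm(b)} If the flow of any map $u_0$ ends in a simple singularity at time $T$, then there are $c>0$ and a neighbourhood of $u_0$ in which an open dense set of maps flow smoothly on $[0,T+c]$.
\end{cor}

To prove this we need to control all simple singularities, however degenerate.

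\begin{thm}\label{rate}
At a simple singularity there is an integer $m\geq1$ such that
$$\sup_\Sigma|\nabla u(t)|=(T-t)^{-m+o(1)}\qquad\text{as }t\uparrow T.$$
\end{thm}

These exponents were predicted in \cite{BHK} and realised by symmetric examples in \cite{RS2}. For recent work on the regularity of $u(T)$ at such singularities, see \cite{SW,HLS,RWW}.

In stereographic coordinates the bubble looks like $p/(z-\xi)$, and a singularity means that $p\in\C$ reaches the origin. We show that $p$ is driven by the $\bar z$-derivative of a nearby smooth flow. This is a local form of the law found in \cite{BHK,DPW}. Analyticity in time of the smooth flows prevents $p$ from vanishing to infinite order. We then show that the four real parameters $(p,\xi)$ are almost neutral for the flow, so that a four-parameter family of singular flows would be determined, almost in a Lipschitz manner, by the three coordinates of the singular point in space-time. That is impossible.

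\section{The flow near a simple singularity}

Until Section \ref{sec_main} we fix a flow with a simple singularity, and constants may depend on it. There is one singular point $x_0$, and along some sequence of times one bubble of degree $\pm1$ carries all the lost energy. After reflecting the target, that bubble is holomorphic. We only consider times close to $T$, and write
$$\de=T-t,\qquad Q_\rho(x,t)=B_\rho(x)\times[t-\rho^2,t].$$
We use freely the small-energy regularity theory of \cite{Struwe} and linear parabolic estimates.

Let $j$ be the complex structure of $\Sigma$, let $J$ be the Jacobian of $u$, and set
$$q=du+u\times(du\circ j).$$
In an isothermal coordinate $z=x+iy$ we identify $q$ with $u_x+u\times u_y$. We normalise its length so that $|q|^2=|\nabla u|^2-2J$. If $D$ denotes covariant differentiation, then $u_t$ is $(D_x-u\times D_y)q$ up to the conformal factor. Commuting derivatives gives
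\begin{equation}\label{qeq}
\cL_uq=0,\qquad \cL_u:=D_t+D^*D+J+K_\Sigma .
\end{equation}
For every one-form $y$ with values in $u^*TS^2$, Kato's inequality reads
\begin{equation}\label{kato}
(\partial_t-\Delta+J+K_\Sigma)|y|\leq|\cL_uy|.
\end{equation}
The next lemma is a local version of an estimate of Song and Waldron \cite{SW}.

\begin{lemma}\label{qbdd}
The form $q$ is bounded on $\Sigma\times[0,T)$.
\end{lemma}

\begin{proof}
For smooth $\chi$, the time derivative of $\int\chi|q|^2$ is at most $C(\|u_t\|_{L^2}^2+\|u_t\|_{L^2})$ in absolute value, so this integral has a limit as $t\uparrow T$. Since the bubble is holomorphic, the limit is $\int\chi|q(T)|^2$. Thus $|q|^2$ does not concentrate. If $q$ were unbounded, we could pick points at which $|q|=R_i\to\infty$ is maximal over all earlier times. As $-J\leq|q|^2/2$, the mean value inequality for \eqref{kato} on $Q_{1/R_i}$ would give $\sup_t\int_{B_{1/R_i}}|q|^2\geq c$, a contradiction.
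\end{proof}

Let $z$ be an isothermal coordinate centred at $x_0$ and isometric there.

\begin{lemma}\label{structure}
The map $u(T)$ is continuous. Let $w$ represent $u$ in a stereographic coordinate centred at $u(x_0,T)$. There is a unique point $\xi(t)$ near $0$ at which $w=\infty$. Put
$$1/p(t)=\partial_z(1/w)(\xi(t),t),\qquad\la=|p|,\qquad\vr=\la+\operatorname{dist}(\cdot,\xi).$$
Then $w(\xi+p\zeta,t)\to1/\zeta$ smoothly locally as $t\uparrow T$, and for all $\ep>0$ and $k\geq1$,
\begin{gather}
|\nabla u|\les\la\vr^{-2}+\vr^{-\ep},\qquad|\nabla^ku|\les\vr^{-k},\label{grad}\\
|\dot p|+|\dot\xi|\les\sup_{Q_\la(\xi,t)}|q|.\label{speed}
\end{gather}
In particular $\la+|\xi|\les\de$.
\end{lemma}

\begin{proof}
We use the classical similarity principle. Choose a small disc around $x_0$ on which $u(T)$ has small energy, and whose boundary $u(T)$ maps to a short curve. At each time write $\partial_{\bar z}u=\mathsf A\cdot u$, where $\mathsf A$ is a smooth function with values in $\mathfrak{sl}_2(\C)$ and $|\mathsf A|\les|q|$. A Neumann series for the Cauchy transform solves $\partial_{\bar z}g=\mathsf Ag$, with $g$ uniformly close to the identity and bounded in every $W^{1,s}$, $s<\infty$. Then $g^{-1}\cdot u$ is holomorphic. Its boundary values lie in a small cap, and it covers the opposite point once because $\int J$ is close to $4\pi$. In a coordinate centred in that cap,
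\begin{equation}\label{factor}
u=g\cdot\Big(f_0(z)+\frac{\tilde p}{z-\tilde\xi}\Big)
\end{equation}
with $f_0$ holomorphic. Energy concentrates at $x_0$, so $\tilde p,\tilde\xi\to0$, and $f_0$ is bounded.

The maps $g\cdot f_0$ are equicontinuous near $0$ and converge to $u(T)$, which is therefore continuous. Moreover $u(\tilde\xi+\tilde p\zeta)$ stays close to a compact family of M\"obius maps sending $\infty$ to $u(x_0,T)$. During a time $|\tilde p|^2$ the map moves by $o(|\tilde p|)$ in $L^2$, so the scale and position of the bubble hardly change. Small-energy regularity now gives smooth convergence at this scale. Hence $\xi$ and $p$ are well defined and smooth in $t$, with $\la\approx|\tilde p|$ and $|\xi-\tilde\xi|\les\la$.

Interior estimates for \eqref{qeq} bound $\la|u_t|+\la^2|\nabla u_t|$ at $\xi$ by $\sup_{Q_\la}|q|$, which gives \eqref{speed}. Consequently $\vr$ is essentially constant on parabolic cylinders of radius $c\vr$. Finally \eqref{factor} gives $|\nabla u|\les\la\vr^{-2}+1+|\nabla g|$, and small-energy regularity on those cylinders yields \eqref{grad}.
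\end{proof}

\section{The motion of the bubble}

Consider an interval $I=[t_0,t_0+h)\subset[0,T)$ and a number $M$ such that
\begin{equation}\label{adm}
\sup_I\la\leq M\les h,\qquad L:=\log(\sqrt h/M)\les1/h.
\end{equation}
Note that $L\approx\log(1/M)\to\infty$ as $t_0\to T$. Let $\chi$ be a cut-off function at scale $\sqrt h$ around $\tilde\xi$. At time $t_0$, remove the bubble by multiplying the pole in \eqref{factor} by $1-\chi$. We call the flow $v$ that starts from the resulting map the \emph{comparison flow} of $I$.

The map $v(t_0)$ is bounded in every $W^{1,s}$, and its form $q_v$ is bounded. So $v$ is smooth for a fixed time, and in particular beyond $T$, with
\begin{equation}\label{vbounds}
|q_v|\les1,\qquad|\nabla^kv|\les(t-t_0)^{-\frac{k-1}2-\frac1{100}}.
\end{equation}
By \eqref{qeq}, also $|\partial_tq_v|\les(t-t_0)^{-1}$.

\begin{lemma}\label{compare}
On $I$, the difference $W=u-v$ satisfies
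$$\|W\|_{L^2}\les M\sqrt L\log L,\qquad\|W\|_{L^1}\les M\sqrt h\log L.$$
\end{lemma}

\begin{proof}
Initially $|W|\les\la/\vr$, with support in $\{\vr\les\sqrt h\}$, so both bounds hold at $t_0$. Let $N=M+\sup_I\|W\|_{L^2}$, which is $O(\sqrt h)$ by the energy inequality, and let $\sigma=t-t_0$. Interior estimates for the linear equation satisfied by $W$ give
\begin{equation}\label{interior}
\|\nabla W\|_{L^2(\vr\geq\rho)}\les\frac N{\min(\rho,\sqrt\sigma)},\qquad
|W|+\vr|\nabla W|\les\frac N\vr\quad\text{where }\vr\les\sqrt\sigma .
\end{equation}

We have $|\nabla u|^2u=2u_x\times u_y+|q|^2u$, omitting conformal factors. With $S=u+v$, it follows that
$$(\partial_t-\Delta)W=\partial_x(W\times S_y)+\partial_y(S_x\times W)+|q|^2W+2\langle q_v,q-q_v\rangle v+|q-q_v|^2v.$$
In the fourth term insert $q-q_v=W_x+v\times W_y+W\times u_y$ and move the derivatives off $W$. We obtain $(\partial_t-\Delta)W=\operatorname{div}G+R_1+R_2$ where, with $\ep=1/100$,
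$$|G|\les|W|\Big(\frac\la{\vr^2}+\vr^{-\ep}+\sigma^{-\ep}\Big),\quad
|R_1|\les|W|\Big(\frac\la{\vr^2}+\vr^{-\ep}+\sigma^{-\frac12-\ep}\Big),\quad
|R_2|\les\min(1,|\nabla W|^2).$$
Splitting at $\vr=N$ and at $\vr=\sqrt N$ respectively, we find
$$\|W\la\vr^{-2}\|_{L^1}\les M':=M\log(2N/M),\qquad\|R_2\|_{L^1}\les N+\min(1,N^2/\sigma).$$

We first apply Duhamel's formula in $L^2$. The part of $G$ bounded by $|W|\la\vr^{-2}$ has $L^2$ norm $O(1)$ and $L^1$ norm $O(M')$. Use the former for time lags below $M^2$. For larger lags, expand the square of the $L^2$ norm and use the bound $Cs^{-2}$ on second derivatives of the heat kernel. The squared contribution is at most
$$CM^2+CM'^2\int_{M^2}^h\!\int_{M^2}^h\frac{ds\,ds'}{(s+s')^2}\les M'^2L .$$
The corresponding part of $R_1$ contributes $O(\sqrt hM')$. All other terms contribute $o(N)$. Here we use $\|W\vr^{-\ep}\|_{L^{3/2}}\les N$, and we estimate $R_2$ in $L^1$ when $\sigma\geq N$ and by $\|R_2\|_{L^2}\les N/\sqrt\sigma$ when $\sigma\leq N$. Thus $N\les M\sqrt L\log(2N/M)$, which is the first claim.

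Next apply Duhamel's formula in $L^1$. Splitting at $\vr=h^3$ gives $\|W\vr^{-\ep}\|_{L^1}\les h^{-3\ep}\|W\|_{L^1}+h^2N$. After absorbing the terms involving $\|W\|_{L^1}$, we get
$$\sup_I\|W\|_{L^1}\les\sqrt hM'+hN+N^2L .$$
By \eqref{adm}, this is $O(M\sqrt h\log L)$.
\end{proof}

Let $v'$ be the comparison flow of an interval of length $O(h)$ that starts at some $t_0'\in I$. Then $\|(v-v')(t_0')\|_{L^1}\les M\sqrt h\log L$. Parabolic smoothing gives, for $t_0'+ch\leq t\leq T$,
\begin{equation}\label{restart}
|\nabla^i\partial_t^k(v-v')|\les h^{-\frac{1+i}2-k}M\log L,\qquad\|v-v'\|_{H^i}\les h^{-\frac i2}M\log L .
\end{equation}

In \eqref{kato} the bubble acts as an absorbing potential, whose effect we now quantify. On a cylinder $Q_\rho$ in our chart, let $r$ be the distance to the axis. Let $\Pi(f)$ be the supremum of the solution of $(\partial_t-\Delta)\psi=f$ with zero parabolic boundary values. For $\la\leq\rho/10$ put
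$$\ell=\log\Big(2+\frac r\la\Big),\qquad\phi_\rho=1-\frac{\log(1+r^2/\la^2)}{\log(1+\rho^2/\la^2)} .$$

\begin{lemma}\label{barrier}
Suppose that $y,V,f_1,f_2\geq0$, that $b\geq0$ is constant, and that
$$(\partial_t-\Delta+V)y\leq Cy+bV+f_1+f_2\quad\text{weakly on }Q_\rho .$$
Let $Y$ be the square of the average of $y^{1/2}$ over $Q_\rho$. Then $y\les Y+b+\Pi(f_1+f_2)$ on $Q_{\rho/2}$. If in addition $V\gtrsim\la^{-2}$ on $B_\la$, and $f_2=f_2(r)$ satisfies $\sup_{B_\la}f_2\les\la^{-2}\int_{B_\rho} f_2$, then
$$y\les b+\Pi(f_1)+\int_{B_\rho}f_2\,\ell+\frac{Y\ell}{\log(\rho/\la)}\quad\text{on }Q_{\rho/4}.$$
\end{lemma}

\begin{proof}
An exponential factor in time removes $Cy$. After subtracting $b$ and the caloric potential of $f_1+f_2$, the positive part of $y$ is subcaloric. The local maximum principle gives the first claim.

For the second, let $\psi_2$ be a radial solution of $-\Delta\psi_2=f_2-\kappa\mathbf 1_{B_\la}$ in the flat chart, where the constant $\kappa$ makes the right side integrate to zero. Its oscillation is $O(\int f_2\ell)$. Adding a constant of that size, we arrange $\psi_2\geq0$ and $(-\Delta+V)\psi_2\gtrsim f_2$. Subtracting $b$, $C\psi_2$ and the caloric potential of $f_1$ from $y$, and taking the positive part, leaves a subsolution of $\partial_t-\Delta+V$ that is $O(Y)$ on $Q_{\rho/2}$.

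Let $\theta(t)$ rise from $0$ at the bottom of $Q_{\rho/2}$ to $1$ at the bottom of $Q_{\rho/4}$, and let $\phi=\phi_{\rho/2}$. Then
$$(\partial_t-\Delta+V)(1-\theta\phi)\geq-C\rho^{-2}\phi-|\Delta\phi| .$$
These two errors can be corrected, as $f_1$ and $f_2$ were, by adding functions of size $O(1/\log(\rho/\la))$. Comparison with the resulting supersolution finishes the proof.
\end{proof}

Given a point $x_1$ with $|x_1|=o(1)$, let $a(t)\in\C$ be the projection of $\frac12q_v(x_1,t)$ onto $T_{u(x_0,T)}S^2$, which we identify with $\C$ through the coordinate $w$. Thus $a$ is essentially $v_{\bar z}(x_1,t)$. Write $I_\alpha=[t_0+\alpha h,t_0+h)$. In the following key lemma, $o(\cdot)$ refers to $t_0\to T$, and is uniform once the constants in the hypotheses are fixed.

\begin{lemma}\label{key}
Fix $0<\alpha<\beta<1$. Suppose that $\La\geq1$, that $\La hL\les1$, and that on $I_\alpha$
$$\|v\|_{C^1}\|v\|_{C^2}+\|v\|_{C^1}^3\les\La,\qquad|a|+h|\dot a|\les LM/h .$$
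Put $d=\inf_{I_\beta}|\xi-x_1|$.

{\rm(i)} On $I_\beta$ we have $|\dot p|+|\dot\xi|\les LM/h+\La d$.

{\rm(ii)} If $d\les LM$, then at every $t\in I_\beta$ with $\la(t)\gtrsim M$ we have
\begin{gather}
\dot p=\frac{2a}L+o\Big(\frac Mh\Big),\qquad\dot\xi=o\Big(\frac Mh\Big),\label{law}\\
|q|\les\frac Mh\log\Big(1+\frac\vr\la\Big)+\La\vr\quad\text{for }\vr\leq c\sqrt h.\label{qlog}
\end{gather}
Moreover, for bounded $s=|z-\xi|^2/\la^2$, with the error measured in the metric of $S^2$,
\begin{equation}\label{profile}
w_{\bar z}=\frac{\dot p}4\Big(1+\frac1s\Big)^2\Big(\log(1+s)-\frac s{1+s}\Big)+o\Big(\frac Mh\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $N=M\sqrt L\log L$ and $V=\frac12|\nabla u|^2$, so that $J+K_\Sigma\geq V-C$. Let $\mathbf a(t)$ be the one-form with constant coefficients that equals $q_v$ at $x_1$. It is determined by $a$ and $v(x_1,t)$, and obeys the bounds assumed for $a$. We work on cylinders $Q_\rho(\xi(t),t)$ lying over $I_\alpha$, and apply \eqref{kato} to
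$$y=q-P_uZ,\qquad Z=q_v-\phi\,\mathbf a .$$
Here $P_u$ is the projection onto $T_uS^2$, and $\phi$ is $0$ or $\phi_\rho$. Since $u$ solves the flow,
$$\cL_u(P_uZ)=P_u(\partial_t+\nabla^*\nabla+J+K_\Sigma)Z+2\langle\nabla_iZ,u\rangle\partial_iu+\langle Z,\partial_iu\rangle\partial_iu .$$
The same expression with $(v,q_v)$ in place of $(u,Z)$ vanishes. Subtracting, and using $\langle\nabla_iq_v,v\rangle=-\langle q_v,\partial_iv\rangle$, gives
\begin{align*}
|\cL_uy|&\les|Z||\nabla W|^2+\La|W|(1+|\nabla W|)+|\nabla v|(|q_v|+|a|)|\nabla W|+F_\phi,\\
F_\phi&:=\frac{LM}h\Big(|\Delta\phi|+(|\nabla\phi|+\phi)(1+|\nabla u|)+\frac\phi h\Big).
\end{align*}
Let $X$ be the supremum of $|\xi-x_1|$ over the cylinder, so that $|Z|\les(1-\phi)|a|+\La(X+\vr)$. By \eqref{grad}, \eqref{vbounds} and \eqref{interior},
$$|W|\les\min(1,N/\vr),\qquad|\nabla W|\les\min\big(\la\vr^{-2}+\vr^{-1/20},\,N\vr^{-2}\big).$$
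Hence
\begin{equation}\label{source}
|\cL_uy|\les\big((1-\phi)|a|+\La X\big)|\nabla W|^2+\La\min\Big(\frac1\vr,\frac{N^2}{\vr^3}\Big)+f+F_\phi ,
\end{equation}
where $f=\La N/\vr+(h^{-1/100}|a|+\La X)|\nabla W|$. As $\Pi(|\nabla W|)\les NL^2$, we have $\Pi(f)\les M/h+\La X$. Note also that $|\nabla W|^2\les V+\La$, and that $|q-P_uq_v|\les N\vr^{-2}$.

\emph{Proof of (i).} Take $\phi=0$. Then $Y\les N/\rho^2$, and the second term of \eqref{source} has potential $O(\La NL)=O(N/h)$. The first part of Lemma \ref{barrier} gives
\begin{equation}\label{crude}
|y|\les LM/\rho^2+\La X\quad\text{on }Q_{\rho/2}.
\end{equation}
By \eqref{speed} the same bound holds for $|\dot p|+|\dot\xi|$; for $\rho\les\la$ this is trivial. So the supremum $X(\gamma)$ of $|\xi-x_1|$ over $I_\gamma$ satisfies
$$X(\gamma)\leq d+\frac{CLM}{\gamma-\gamma'}+C\La h\,X(\gamma'),\qquad\alpha\leq\gamma'<\gamma\leq\beta .$$
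Since $\La h\to0$, the usual iteration gives $X(\gamma)\les d+LM$ for each fixed $\gamma>\alpha$. This proves (i), on any $I_\gamma$ with $\gamma>\alpha$.

\emph{Proof of (ii).} Now $\La X\les M/h$. Suppose that $\la(t)\gtrsim M$, that $h/L\les\rho^2\les h$, and that $p$ and $\xi$ vary by at most $\la(t)/10$ on $[t-\rho^2,t]$. Take $\phi=\phi_\rho$, and note that $\log(\rho/\la)\approx L$. We have
$$(1-\phi)|a||\nabla W|^2+F_\phi\les\frac Mh\frac\la{\vr^3}+\frac{LM}h\Big(\min\Big(\vr^{-\frac1{10}},\frac{N^2}{\vr^4}\Big)+\frac\la{\vr^2}+\frac{\vr^{-3/2}}L+\frac\phi h\Big).$$
The bracket has potential $O(1/L)$. We apply the second part of Lemma \ref{barrier}, with $f_2$ comparable to $(M/h)\la\vr^{-3}+\La\min(\vr^{-1},N^2\vr^{-3})$. Since $\int f_2\ell\les M/h+\La N\log L\les M/h$, the result is
\begin{equation}\label{fine}
|y|\les M/h+Y\ell/L\quad\text{on }Q_{\rho/4}.
\end{equation}

By (i) we may first take $\rho^2=ch/L$. Then $Y\les LM/h$ by \eqref{crude}, so \eqref{fine} and \eqref{speed} give $|\dot p|+|\dot\xi|\les M/h$ whenever $\la\gtrsim M$. We may therefore take $\rho^2=ch$, and then $Y\les N/h=o(LM/h)$. This proves \eqref{qlog}.

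Finally, take any sequence of such times, and rescale space by $\la$, time by $\la^2$ and $q$ by $h/M$. A subsequence converges smoothly to an ancient solution $q_\infty$ of $\cL q_\infty=0$ over the static bubble. Over $w=p/z$, a form with coordinate expression $w_{\bar z}$ produces the velocity
$$4(1+|w|^2)^2\,\partial_z\big((1+|w|^2)^{-2}w_{\bar z}\big).$$
For the main term in \eqref{profile} this equals $\dot p/z$. As that velocity is holomorphic, the main term is a stationary solution of $\cL q=0$. It grows like $\frac12\dot p\log(r/\la)$, while $(1-\phi)a$ grows like $(a/L)\log(r/\la)$. By \eqref{fine}, $q_\infty$ differs by a bounded amount from the stationary solution with coefficient $\lim 2ha/(LM)$ in place of $\dot p$. A bounded ancient solution vanishes, by Lemma \ref{barrier} with $C=0$ and $\rho\to\infty$. This identifies the limits of $q$ and $u_t$, and proves \eqref{law} and \eqref{profile}.
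\end{proof}

By \eqref{vbounds}, we can always take $\La=h^{-3/5}$ when $L\les\log(1/h)$.

\section{Proof of Theorem \ref{rate}}

Since $\sup|\nabla u|\approx1/\la$, the theorem is contained in the following statement.

\begin{prop}\label{typeI}
We have $\la=\de^{m+o(1)}$ for some integer $m\geq1$. There is $K$ such that, near $T$,
\begin{equation}\label{K}
\begin{gathered}
\de^K\leq\la\leq K\de,\qquad|\dot p|\leq K\la/\de,\qquad|\nabla u|\leq K(\la\vr^{-2}+\de^{-1/10}),\\
|q|\leq K\min\Big(1,\ \frac\la\de\log\Big(1+\frac\vr\la\Big)+\de^{-3/5}\vr\Big),\qquad
|u_t|\leq K\Big(\frac1\de\sqrt{\frac\la\vr}+\de^{-3/5}\Big).
\end{gathered}
\end{equation}
Moreover $|\xi|=o(\la)$, and \eqref{profile} holds with error $o(\la/\de)$.
\end{prop}

\begin{proof}
\emph{Step 1: a dichotomy.} Let $\de_j=2^{-j}$ and $I^j=[T-\de_j,T)$. Let $A_j$ be the function $a$ for the comparison flow of $I^j$, with $x_1=x_0$. Fix an integer $n\geq2$ and set
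$$M_j=\sup_{I^j}\la+\de_j^{n+1},\quad\mu_j=\frac{jM_j}{\de_j},\quad
c_j=\big(\de_j^kA_j^{(k)}(T)\big)_{0\leq k<n},\quad r_j=\de_j^n\sup_{I^{j+1}}|A_j^{(n)}| .$$
Let $S_j=\sup_{I^{j+1}}(|A_j|+\de_j|\dot A_j|)$, so that $S_j\les\min(1,|c_j|+r_j)$. Apply Lemma \ref{key} on $I^j$ with $M=M_j+\de_jS_j/j$, $\alpha=\frac12$ and $\beta=\frac34$. Here $d=0$ and $L\approx j$. Since $p(T)=0$, and \eqref{law} holds above any fixed fraction of $M$, we get
$$\mu_{j+2}\les|c_j|+r_j+j\de_j^n+o(\mu_j).$$
By \eqref{restart},
$$c_{j+1}^k=2^{-k}c_j^k+o(\mu_j),\qquad r_{j+1}\leq2^{-n}r_j+o(\mu_j).$$
For small fixed $\ep$ and large $j$, the quantity $y_j=r_j+\ep(2^{-n}\mu_j+\mu_{j+1})+j\de_j^n$ therefore satisfies
$$y_{j+1}\leq2^{-n+1/2}y_j+C|c_j|,\qquad|c_{j+1}|\geq2^{-n+1}|c_j|-o(y_j).$$

Fix a large $R$. If $y_j\leq R|c_j|$ for one large $j$, then this persists for all later $j$. In that case $c_{j+1}^k=2^{-k}c_j^k+o(|c_j|)$. By Poincar\'e's theorem on recurrences \cite{MN}, there is then one component of $c_j$ compared with which all the others are negligible. Also $r_j=o(|c_j|)$. Thus there are an integer $k\geq0$ and numbers $\gamma_j\in\C\setminus\{0\}$ with
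\begin{equation}\label{finite}
A_j(T-\de_js)=\gamma_j(s^k+o(1))\text{ in }C^1[0,\tfrac12],\qquad\frac{\gamma_{j+1}}{\gamma_j}\to2^{-k},\qquad M_j\les\frac{\de_j|\gamma_j|}j .
\end{equation}
Otherwise $y_j\les\de_j^{n-1}$. If this second alternative occurs for every $n$, then
\begin{equation}\label{flat}
\la=O(\de^n)\text{ for all }n,\qquad A_j^{(k)}(T)\to0\text{ for all }k .
\end{equation}

\emph{Step 2: the case \eqref{finite}.} Apply Lemma \ref{key} with $M=C\de_j|\gamma_j|/j$, and put
$$P_j(s)=\frac{L\,p(T-\de_js)}{\de_j\gamma_j},\qquad0<s\leq\tfrac14 .$$
Then $|P_j(s)|\les\sqrt s$, and $P_j'=-2s^k+o(1)$ wherever $|P_j|$ exceeds a fixed positive number. So every subsequence has a further subsequence that converges uniformly, and the limit has the form
$$P(s)=-\frac2{k+1}\big(s^{k+1}-s_0^{k+1}\big)_+,\qquad0\leq s_0\leq\tfrac14 .$$

We claim that $s_0=0$. If not, let $t_*=T-\de_js_0/2$ and $x_1=\xi(t_*)$. Let $H^i$ be the interval centred at $t_*$ of length $h_i=8^{-i}\sigma\de_j$, with $\sigma$ small and fixed. Let $a_i$ be the function $a$ for its comparison flow, and put
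$$\hat M_i=\frac{|a_i(t_*)|\,h_i}{10(k+3)\log(1/h_i)} .$$
For large $j$ we prove by induction on $i$ that
\begin{equation}\label{descent}
\la\leq\hat M_i\text{ on }H^i,\qquad h_i|\dot a_i|\leq\tfrac1{10}|a_i(t_*)|\text{ on }H^i_{1/8},\qquad|a_i(t_*)|\geq h_i^{k+1}.
\end{equation}
For $i=0$ this follows from \eqref{finite}, \eqref{restart} and the vanishing of $P$ near $s_0/2$. Moving the base point from $x_0$ to $x_1$ costs only $o(|\gamma_j|)$, because $|x_1|\les\de_j|\gamma_j|$ by Lemma \ref{key}(i).

Assume \eqref{descent} for $i$. By \eqref{restart}, both $a_{i+1}-a_i$ and $h_i(\dot a_{i+1}-\dot a_i)$ are $o(|a_i(t_*)|)$ on $H^{i+1}_{1/8}$. This gives the last two claims for $i+1$, and $\hat M_{i+1}\geq\hat M_i/10$. By \eqref{law}, on $H^i_{1/4}$ and while $\la\geq\hat M_i/20$, the velocity $\dot p$ equals the constant $2a_i(t_*)/L$ up to a relative error $\frac15$. Here $L\leq(k+3)\log(1/h_i)$. Suppose that $\la>\hat M_{i+1}$ somewhere in $H^{i+1}$. Follow $p$ for a time $h_i/8$, forwards or backwards, in whichever direction this constant velocity increases $|p|$. Then $|p|$ exceeds $\hat M_i$, which is impossible. This completes the induction. But \eqref{descent} for all $i$ forces $\la(t_*)=0$, so the claim is proved.

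Hence $\la\approx M$ on $[T-\de_j/4,T-\de_j/8]$, and $\la=\de^{k+1+o(1)}$. Lemma \ref{key}(ii) now applies at every time near $T$. It gives \eqref{profile} and the bounds for $\dot p$ and $q$, and integrating $\dot\xi=o(\la/\de)$ gives $|\xi|=o(\la)$. The bound for $u_t$ follows from interior estimates for \eqref{qeq} at scale $\min(\vr,\sqrt\de)$. The bound for $\nabla u$ follows from \eqref{grad} with $\ep$ small.

\emph{Step 3: the case \eqref{flat} does not occur.} We shall prove the following.

\medskip\noindent
\emph{Claim.} Start with $\de_0$ small and $L_0=100\log(1/\de_0)$, so that $\la\leq\min(e^{-L_0},\de^{100})$ for $\de\leq\de_0$. With $n=\lceil L_0^{3/2}\rceil$, we then have $\la\leq(\de/\de_0)^n$ for $\de\leq\de_0$. Moreover the argument can be repeated indefinitely, replacing $(\de_0,L_0)$ each time by $(\de_0e^{-\lceil2L_0\rceil/n},2L_0)$.

\medskip
The successive values of $\de_0$ have a positive limit, because the sum of the numbers $L_0^{-1/2}$ converges. At that limit $\la$ would vanish before time $T$, which is the desired contradiction.

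To prove the claim, redefine $\de_j=\de_0e^{-j/n}$ and $t_j=T-\de_j$. Let $v_j$ be the comparison flow of $[t_j,t_{j+8})$, an interval of length $h_j\approx\de_j/n$. We may use \eqref{restart} with $M=M_j^*:=e^{-L_0/2}\de_j^{50}$. It shows that the $H^4$ norms of $v_{j+1}-v_j$ on $[t_{j+2},T]$ have sum $O(e^{-L_0/4})$. The first flow of each repetition is equally close to a flow of the preceding one. The very first flow is close to a dyadic flow of Step 1, and those are bounded in $H^4$ by \eqref{flat} and \eqref{restart}. So $v_j$ is bounded in $H^4$ on $[t_{j+1},T]$, uniformly in $j$, in $\de_0$ and over all repetitions. In particular we can take $\La=1$.

We now pass to complex time, regarding $v_t=\Delta v+(\nabla v\cdot\nabla v)v$ as an equation for $\C^3$-valued functions. If $|\de-\tau|<\de$, then $|\tau|^2\leq2\de\operatorname{Re}\tau$, so along the segment from $0$ to $\tau$,
$$\int_0^\tau\|e^{(\tau-\tau')\Delta}\|_{H^{i-1}\to H^i}\,|d\tau'|\les\frac{|\tau|}{\sqrt{\operatorname{Re}\tau}}\les\sqrt\de .$$
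By contraction, data bounded in $H^4$ at time $T-\de$ generate a bounded holomorphic solution on the disc $|T-t|<\de$, once $\de$ is small. Duhamel's formula along the same segments shows that the difference $f$ of two such solutions satisfies
$$\|f(\tau)\|_{H^1}\les\|f(0)\|_{H^1},\qquad\|f(\tau)\|_{H^3}\les\min\big(\|f(0)\|_{H^3},\ \|f(0)\|_{H^1}/\operatorname{Re}\tau\big).$$

Let $B_j(\zeta)=\sum_\nu B_{j,\nu}\zeta^\nu$ be the holomorphic extension of $(\operatorname{Re}a,\operatorname{Im}a)(T-\zeta)$ for $v_j$, with $x_1=x_0$. Let $b_j=B_{j+1}-B_j$, with coefficients $b_{j,\nu}$. From \eqref{restart} and $\|f\|_{C^1}^2\les\|f\|_{H^1}\|f\|_{H^3}$ we obtain, for any admissible $M$,
$$|b_j(\de_{j+2}e^{i\theta})|\les\frac{M\log L}{\sqrt{h_j(h_j+\de_j\theta^2)}},\qquad|\theta|\leq\pi .$$
Integrating over the circle gives
\begin{equation}\label{coeff}
|b_{j,\nu}|\les\frac{M\log L}{h_j}\,\frac{\log n}{\sqrt n}\;\de_{j+2}^{-\nu} .
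\end{equation}
By \eqref{flat}, and \eqref{restart} applied to compare $v_j$ with the dyadic flows, $B_{j,\nu}\to0$ as $j\to\infty$ for each $\nu$. Thus for every $i$,
\begin{equation}\label{split}
B_i(\zeta)=\sum_{\nu\geq n}\Big(B_{0,\nu}+\sum_{j<i}b_{j,\nu}\Big)\zeta^\nu-\sum_{\nu<n}\sum_{j\geq i}b_{j,\nu}\zeta^\nu .
\end{equation}

Let $\Theta$ be the supremum of $\la\,(\de_0/\de)^{n+1/2}$ over $\de\leq\de_0$. By \eqref{flat} it is attained, at some time $t^*$. Suppose that $\Theta\geq1$, and put
$$M_j=\Theta(\de_j/\de_0)^{n+1/2},\qquad L^{(j)}=\log(\sqrt{h_j}/M_j).$$
Since $\la\leq e^{-L_0}$, we have $t^*\in[t_{j_*+5},t_{j_*+6}]$ for some $j_*\geq0$, and $M_{j_*}\approx\la(t^*)$. For $i\geq j_*$ it follows that
$$M_i\les M_i^*,\qquad L_0+\log(1/\de_i)\les L^{(i)}\leq2i\les1/h_i .$$
Fix such an $i$, and use \eqref{coeff} with $M=\min(M_j,M_j^*)$. The factor $\log L$ there is at most $C(1+(j-i)_+/n)\log L^{(i)}$. For $|\zeta|\leq\de_{i+3}$, each term $b_{j,\nu}\zeta^\nu$ that occurs in \eqref{split} is then bounded by
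$$C\,\frac{M_i\log L^{(i)}}{h_i}\,\frac{\log n}{\sqrt n}\Big(1+\frac{(j-i)_+}n\Big)\exp\Big(-\frac{|\nu-n+\frac12|\,|j-i|+\nu}n\Big).$$
The sum of the last two factors over $j$ is $O(ne^{-\nu/n}/|\nu-n+\frac12|)$, and summing over $\nu$ gives $O(n\log n)$. The terms $B_{0,\nu}$ contribute $O(n(\de_i/\de_0)^n)=O(M_i/h_i)$. As $\sqrt n\les(L^{(i)})^{3/4}$, we conclude that
$$\sup_{|\zeta|\leq\de_{i+3}}|B_i|\les\frac{M_i}{h_i}\sqrt n\,(\log n)^2\log L^{(i)}=o\Big(\frac{L^{(i)}M_i}{h_i}\Big).$$
Cauchy's estimate gives the same bound for $h_i|\dot a|$ after time $t_{i+4}$.

Lemma \ref{key} therefore applies to every $v_i$ with $i\geq j_*$, taking $\alpha=0.55$ and $\beta=0.6$. Summing part (i) over $i$, and absorbing the terms $h_id$, gives $|\xi|\les L^{(j_*)}M_{j_*}$ after time $t_{j_*+5}$. Part (ii) then shows that $\la$ changes by only $o(M_{j_*})$ between $t^*$ and $t_{j_*+7}$. During that time the upper bound $\Theta(\de/\de_0)^{n+1/2}$ falls by a factor of at least $e$. This contradiction proves $\Theta<1$, and with it the claim.
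\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_main}

We now compare two singular flows, so we need uniform constants. We take all coordinates $z$ from one precompact family. Call a flow \emph{$(K,\theta)$-regular on $[t_0,T)$} if $T-t_0\leq\theta$ and the following hold on that interval: the bounds \eqref{K} are satisfied, $|\xi|\leq\theta\la$, and for $|\zeta|\leq1/\theta$ the map $w(\xi+p\zeta)$ is within $\theta$ of $1/\zeta$ in $C^2$, while the error in \eqref{profile} is at most $\theta\la/\de$. By Proposition \ref{typeI}, every flow with a simple singularity has this property for some $K$, every $\theta>0$, and $t_0$ close enough to $T$.

The difference of two flows $u$ and $u'$ satisfies an exact linear equation. Lift them locally to unit vectors $\Psi,\Psi'\in\C^2$, with connections $D$ such that $\langle\Psi,D\Psi\rangle=\langle\Psi',D\Psi'\rangle=0$. The flow becomes $D_t\Psi=D_iD_i\Psi+|D\Psi|^2\Psi$. Write $\bar D=D_x+iD_y$ and $\Psi^\perp=(-\bar\Psi_2,\bar\Psi_1)$, and define $b$ and $c$ by
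$$\bar D\Psi=b\,\Psi^\perp,\qquad(D_x-iD_y)\Psi=c\,\Psi^\perp .$$
Thus $|b|=|q|/2$ and $|c|\les|\nabla u|$. The curvature is $F=i[D_x,D_y]=|D\Psi|^2-|b|^2$. Consider the sections
$$\vph=\det(\Psi,\Psi'),\qquad\eta=\bar D\vph .$$
We have $|\vph|=|u-u'|/2$. Choosing $\langle\Psi,\Psi'\rangle\geq0$ at a given point shows that $\eta=b'-b+O(|\vph|(|b|+|b'|))$. Since $\det(\Psi^\perp,\Psi'^\perp)=\bar\vph$, the product rule gives
\begin{equation}\label{diffeq}
D_t\vph=-\bar D^*\bar D\vph+\mathcal B\vph,\qquad\mathcal B\vph=(|b|^2+|b'|^2)\vph-(bc'+cb')\bar\vph .
\end{equation}
We shall also use
\begin{equation}\label{weitz}
\bar D\bar D^*=D^*D+F+F'+K_\Sigma,\qquad|[D_t,\bar D]|\les|u_t||\nabla u|+|u_t'||\nabla u'| .
\end{equation}

Primes will denote the quantities belonging to $u'$. Let $\bar\la=\max(\la,\la')$ and $r=\operatorname{dist}(\cdot,x_0)$, and define
$$\|\vph\|_t^2=\int\frac{|\vph(t)|^2}{1+r/\sqrt\de},\qquad\mathcal O(t)=\int|\vph(t)|^2\min\Big(\frac r{\sqrt\de},\frac{\sqrt\de}r\Big).$$
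The next lemma says that a difference concentrated at the bubble stays there, and barely decays.

\begin{lemma}\label{cone}
There is a universal $\Gamma\geq2^{10}$ such that for each $K$ there exist $C_1,\ep,\theta>0$ with the following property. Let $u,u'$ be $(K,\theta)$-regular from time $t$ on, with $|u(x_0,T)-u'(x_0',T')|\leq\theta$ and
\begin{equation}\label{close}
|T-T'|\leq\theta\de,\qquad\operatorname{dist}(x_0,x_0')\leq\theta\bar\la(t).
\end{equation}
Suppose that
\begin{equation}\label{incone}
\mathcal O(t)\leq\ep\|\vph\|_t^2,\qquad\de\|\eta\|_t^2\leq C_1\|\vph\|_t^2 .
\end{equation}
Then $\|\vph\|_t\leq\bar\la|\log\bar\la|$. Moreover \eqref{incone} holds again at time $\hat t=T-\de/\Gamma$, and $\|\vph\|_{\hat t}\geq\frac12\|\vph\|_t$.
\end{lemma}

\begin{proof}
It suffices to verify the conclusions along any sequence of such pairs with $\theta\to0$ and $\vph\neq0$, passing to subsequences freely. Rescale parabolically so that $[t,\hat t]$ becomes $[-1,-1/\Gamma]$. Let $\|\cdot\|$ be the $L^2$ norm with weight $(1+r)^{-1}$. Now $\bar\la\to0$, and \eqref{K} gives
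\begin{equation}\label{Bbound}
|u_t|+|u_t'|\les1,\qquad|\mathcal B|\les o(1)+\bar\la\log\Big(2+\frac r{\bar\la}\Big)\Big(\frac\la{\vr^2}+\frac{\la'}{\vr'^2}\Big).
\end{equation}

We first claim that, uniformly in time,
\begin{equation}\label{neutral}
\|\mathcal B\vph\|\leq C(K)\|\vph\|,\qquad\int\chi^2\,\bar\vph\,\mathcal B\vph=o\big(\|\vph\|^2+\|\eta\|^2\big),
\end{equation}
for any fixed cut-off function $\chi$ equal to $1$ near $0$. Take any sequence of times. The last term in \eqref{Bbound} has $L^2$ norm $O(\bar\la)$, and $|\vph|\leq1$. So if $\|\vph\|/\bar\la\to\infty$, then $\|\mathcal B\vph\|=o(\|\vph\|)$ and both assertions hold.

Suppose instead that $\|\vph\|/\bar\la$ is bounded. Then the limits of $u$ and $u'$ at scale $\bar\la$ differ by a function in $L^2(\C)$, so they have the same value and the same $1/\zeta$ coefficient at infinity. Both have their pole at $0$, so they coincide. Hence $\la'/\la\to1$ and $|\mathcal B|\les o(1)+\la/\vr$, which gives the first assertion. For the second, only the regions $\vr\leq R\la$ with $R$ fixed matter. In the variable $\zeta$, the sections $\la\vph/(\|\vph\|+\|\eta\|)$ converge in $L^2_{loc}$ to a square integrable holomorphic section. In the gauge $\Psi=(\zeta,1)/\sqrt{1+|\zeta|^2}$, such a section is a constant multiple of $(1+|\zeta|^2)^{-1}$. In the same gauge, the rescaled limits of $c$ and $c'$ are radial, and by \eqref{profile} those of $b$ and $b'$ are $\zeta^2$ times radial functions. The limit of $(bc'+cb')\bar\vph^2$ therefore integrates to zero over circles. This proves \eqref{neutral}.

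Divide $\vph$ and $\eta$ by the initial norm $\mathcal N$ of $\vph$. Energy estimates for \eqref{diffeq} and for its $\bar D$ derivative, using \eqref{weitz}, \eqref{Bbound} and \eqref{neutral}, give
\begin{gather*}
\frac d{dt}\|\vph\|^2+\|\eta\|^2\les\|\vph\|^2,\\
\frac d{dt}\|\eta\|^2+c\,\|D\eta\|^2+c\,\big\|(|\nabla u|+|\nabla u'|)\eta\big\|^2\les\|\eta\|^2+\|\vph\|^2 .
\end{gather*}
So $\|\eta\|^2\leq C(K)$ at the final time, whatever its initial value, and we set $C_1=4C(K)$. By \eqref{incone}, $\eta$ is then bounded in $L^\infty L^2_{loc}\cap L^2L^6_{loc}$ on the whole interval.

Away from $r=0$ the connections become trivial and $\mathcal B\to0$, so $\vph$ converges there to a solution $\vph_\infty$ of the heat equation. Both $\vph_\infty$ and $\partial_{\bar z}\vph_\infty$ are square integrable near $0$. Hence $\vph_\infty\in L^\infty H^1_{loc}$, and it solves the heat equation across $r=0$. At each time,
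$$|\vph|^2\rightharpoonup|\vph_\infty|^2+\mathfrak m\,\delta_{\{0\}}$$
for some point mass $\mathfrak m$.

Test \eqref{diffeq} with $\chi^2\vph$, where $\chi$ cuts off at radius $\sigma$. In the limit, the time integrals of $\int\chi^2|\eta|^2$ and $\int|\nabla\chi||\vph||\eta|$ are $O(\sigma^{4/3})$ and $O(\sigma^{1/3})$, and the term with $\mathcal B$ disappears by \eqref{neutral}. Letting $\sigma\to0$ shows that $\mathfrak m$ is constant in time. Initially, the part of $\|\vph\|^2=1$ that is not concentrated at $0$ is at most $C\ep/\sigma+C(K)\sigma^{4/3}$, for any $\sigma\leq1$. So $\mathfrak m\geq3/4$ if $\ep$ is small, which gives the lower bound for $\|\vph\|_{\hat t}$ and the second inequality of \eqref{incone} at time $\hat t$.

The heat kernel representation and $\mathcal O\leq\ep$ give, with universal constants, $\int_{1/2\leq r\leq1}|\vph_\infty|^2\les\ep$ at all times, and $|\vph_\infty|^2\les\ep$ on $r\leq1$ at the final time. An energy estimate with weight $1/r$, cut off inside $r=1$, then yields $\int_{r\geq1}|\vph|^2/r\les\ep+o(1)$. Therefore
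$$\mathcal O(\hat t)\leq C\Gamma^{-1/2}\ep+o(1),$$
and a large universal $\Gamma$ restores the first inequality of \eqref{incone}.

Finally, represent $u$ and $u'$ by $w$ and $w'$ in one chart on $C\bar\la\leq r\leq1$, at the initial time. There $|w-w'|\approx\mathcal N|\vph|$ and $|\partial_{\bar z}(w-w')|\les\mathcal N(|\eta|+|\vph|)$. Cutting off at $r\approx\bar\la$ and using the Cauchy--Pompeiu formula, we write $w-w'$ near $0$ as $O(\bar\la/(\bar\la+r))$ plus a function of $H^1$ norm $O(\mathcal N)$. Since $\mathfrak m>0$, this forces $\mathcal N^2\les\bar\la^2|\log\bar\la|$. Scaling back gives the remaining conclusion.
\end{proof}

Suppose that $u,u'$ satisfy all the hypotheses of Lemma \ref{cone} at a time $t_0$, except possibly \eqref{close}. We claim that
\begin{equation}\label{holder}
\|\vph\|_{t_0}\leq C\big(|T-T'|+\operatorname{dist}(x_0,x_0')\big)^{4/5},
\end{equation}
where $C$ depends on $K$ and on a lower bound for $T-t_0$. This is trivial if \eqref{close} fails at $t_0$. Otherwise we iterate the lemma. As $\Gamma\geq2^{10}$ and $\bar\la\les\de$, at each step we have
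$$\|\vph\|_{t_0}\les\de^{-1/10}\bar\la|\log\bar\la|\les\bar\la^{4/5}.$$
If the iteration never stops, then $\|\vph\|_{t_0}=0$. If it stops, then \eqref{close} fails at the next step, and so $\bar\la\les|T-T'|+\operatorname{dist}(x_0,x_0')$. This proves \eqref{holder}.

\begin{proof}[Proof of Theorem \ref{main}]
We first find four directions that satisfy \eqref{incone}. Given a flow with a simple singularity, vary $\tilde p$ and $\tilde\xi$ in \eqref{factor}, keeping $g$ and $f_0$ fixed. This produces sections $\vph$ of $u^*TS^2$, depending linearly on $(\alpha,\beta)\in\C^2$, with
$$|\vph|\approx|\alpha(z-\tilde\xi)+\beta\tilde p|\,\vr^{-2}.$$
All the varied maps solve the same equation $\partial_{\bar z}u=\mathsf A\cdot u$, so $|\bar D\vph|\les|\vph|$. After cutting off at radius $\sqrt\de$, we have
$$\|\vph\|_t^2\approx|\alpha|^2\log(\sqrt\de/\la)+|\beta|^2,\qquad\mathcal O(t)+\de\|\bar D\vph\|_t^2\les|\alpha|^2+o(|\beta|^2).$$
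So for $t$ near $T$ there is a real four-dimensional space of sections whose nonzero elements satisfy \eqref{incone} strictly.

For $K\in\mathbb N$ and rational $t_0$, let $\mathcal S(K,t_0)$ be the set of initial maps whose flow has a simple singularity at some $T>t_0$, is $(K,\theta(K))$-regular on $[t_0,T)$, and admits such a space at time $t_0$. These countably many sets cover the set in the theorem.

Fix $u_0\in\mathcal S(K,t_0)$, and parametrise nearby maps as $(u_0+f)/|u_0+f|$, with $f$ a smooth section of $u_0^*TS^2$. The linearised flow from time $0$ to time $t_0$ has dense range in $C^1$, by backward uniqueness for its adjoint \cite{LM}. So there is a four-dimensional space $X$ of smooth sections $f$ whose nonzero elements evolve to satisfy \eqref{incone} strictly at time $t_0$.

Let $\mathcal U\subset\mathcal S(K,t_0)$ consist of those maps for which the quadruple $(u_0,T,x_0,u(x_0,T))$ lies in a small neighbourhood of the given one. Suppose that $f,f'$ represent maps in $\mathcal U$, and that the direction of $f-f'$ is sufficiently close to $X$ in $C^3$. The flow up to time $t_0$ depends in a $C^1$ manner on its initial data. Hence $\vph(t_0)$ satisfies \eqref{incone}, and $\|\vph\|_{t_0}\gtrsim\|f-f'\|_{C^3}$. By \eqref{holder},
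$$\|f-f'\|_{C^3}\les\big(|T-T'|+\operatorname{dist}(x_0,x_0')\big)^{4/5}.$$

Suppose that $\mathcal U$ were dense in some open set. For large $k$, that open set contains $k^4$ points of one translate of $X$ at mutual distance at least $c/k$. Approximate them closely by elements of $\mathcal U$. Their singular points $(x_0,T)$ are then $k^4$ points in a bounded part of $\Sigma\times\R$, at mutual distance at least $ck^{-5/4}$. This requires $k^4\les k^{15/4}$, which is false for large $k$. So $\mathcal U$ is nowhere dense. The space of quadruples is a separable metric space, so countably many sets $\mathcal U$ cover $\mathcal S(K,t_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Smooth existence on a given compact time interval is an open condition, and $C^\infty(\Sigma,S^2)$ is a Baire space. In (a) every singularity is simple, so the claim follows from Theorem \ref{main}.

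For (b), it suffices to show that all singularities of nearby flows before some time $T+c$ are simple. Let $u_0^i\to u_0$, with singular times $T_i\leq T+1/i$. Then $T_i\to T$, and the energies just before $T_i$ are at most $E(u(T))+4\pi+o(1)$. The flows are uniformly H\"older continuous into $L^2$, so $u^i(T_i)\to u(T)$ in $L^2$, and $\liminf E(u^i(T_i))\geq E(u(T))$. For large $i$ the loss is therefore less than $8\pi$.
\end{proof}

\begin{rmk}
The balancing in \cite{T20} rules out singularities for every degree one map of small excess energy. Corollary \ref{cor} shows that a generic such map avoids finite-time singularities without being balanced. Our results say nothing about concentration as $t\to\infty$, or about singular times at which $8\pi$ or more energy is lost. For the latter, one would need to control the difference of two flows near several bubbles that collapse at different rates.
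\end{rmk}

\end{document}
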